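# A Full Complexity Trichotomy for Fermionic Local Hamiltonian Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A fermionic local Hamiltonian problem asks for the ground energy of a weighted sum of interactions drawn from a fixed set. We classify this problem for every finite set of interactions with algebraic coefficients, of any locality and with no auxiliary terms assumed. The problem is in P if all interactions are quadratic. Otherwise it is NP-complete if they are all diagonal, and QMA-complete in every remaining case. One step of the proof resembles the mountain construction for Boolean Holant problems: we contract an interaction until only a neutral layer and an extreme layer remain. A selection lemma for mean-field ancillas justifies the contractions, and linear substitutions then reduce the classification to quartic terms.

## 1 Introduction

The ground energy of a many-body system is the smallest eigenvalue of a sum of local terms. For diagonal terms, finding it is a weighted constraint satisfaction problem such as Max-Cut. For general terms it is QMA-complete [KSV02]. Between these extremes, one would like to read off the complexity from the list of permitted interactions.

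Fermions have two evident special cases. Quadratic Hamiltonians describe free particles and are solved by linear algebra. Polynomials in the occupation numbers describe classical lattice gases. We prove that every other choice of fermionic interactions is QMA-complete.

### 1.1 From constraint satisfaction through spin systems to fermions

Schaefer classified Boolean constraint satisfaction [Sch78], and Jonsson treated its optimization version with weights of both signs [Jon00]. Cubitt and Montanaro proved a quantum analogue for two-qubit interactions [CM16]. Together with [BH17], their theorem gives four cases: P, NP-complete, StoqMA-complete and QMA-complete. They also treated higher locality when all one-qubit terms are free, and Piddock and Montanaro extended that result to qudits [PM21]. Recent work restricts the signs or values of the weights [MS26, Hec26].

For fermions, hardness has been proved for particular families. These include arbitrary two-body interactions [LCV07], the Hubbard model with local magnetic fields [SV09], and electronic structure in a fixed basis [OIWF22]. We know of no earlier classification, even for interactions on two modes.

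| Particles | Interactions | Auxiliary terms | Classification |
|---|---|---|---|
| Qubits | two-local | none | [CM16, BH17] |
| Qubits | any locality | all one-site terms | [CM16] |
| Qudits | any locality | all one-site terms | [PM21] |
| Fermionic modes | any locality | none | This paper |

**Table 1.** Classifications of ground energy problems with weights of both signs.

The spin classifications do not transfer through the Jordan–Wigner map, which turns one interaction into strings of unbounded length. The answers also differ. Fermionic hopping is tractable, whereas its qubit counterpart, the XY interaction, is QMA-complete.

### 1.2 Our result: the full trichotomy

Let $c_1,c_2,\dots$ be fermionic annihilation operators. An *interaction* on $k$ modes is a Hermitian polynomial in $c_1,c_1^\dagger,\dots,c_k,c_k^\dagger$ with algebraic coefficients and only terms of even degree. It is *quadratic* if it has degree at most two. It is *diagonal* if it is a polynomial in the operators $n_j=c_j^\dagger c_j$.

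For a finite set $S$ of interactions, an *$S$-Hamiltonian* is a constant plus a rational linear combination of members of $S$, each applied to an ordered tuple of distinct modes. Write $\lambda(H)$ for the least eigenvalue of $H$ on Fock space. The promise problem $\mathrm{FH}(S)$ is to distinguish $\lambda(H)\le E_0$ from $\lambda(H)\ge E_1$, where $E_0<E_1$. The number of modes, the total absolute weight and $1/(E_1-E_0)$ count in unary toward the input size.

**Theorem 1.1 (Full trichotomy).** *Let $S$ be a finite set of interactions.*

1. *If every member of $S$ is quadratic, then $\mathrm{FH}(S)$ is in* P.
2. *Otherwise, if every member is diagonal, then $\mathrm{FH}(S)$ is* NP*-complete.*
3. *Otherwise, $\mathrm{FH}(S)$ is* QMA*-complete.*

*Hardness holds under polynomial-time many-one reductions.*

There is no StoqMA case. Each of the following interactions is QMA-complete on its own:

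- the spinless $t$–$V$ interaction $c_1^\dagger c_2+c_2^\dagger c_1+Vn_1n_2$, for any fixed real algebraic $V\ne0$;
- the pairing term $c_1^\dagger\cdots c_{2r}^\dagger+c_{2r}\cdots c_1$, for any $r\ge2$;
- any nonquadratic interaction in the Majorana operators $c_j+c_j^\dagger$.

As in [CM16], weights have both signs and the interaction hypergraph is unrestricted. The theorem does not cover models in which several modes are tied into a site.

### 1.3 Proof organization

In dispensing with auxiliary terms, we follow Liu, Meng and Wang [LMW26], who classified Boolean Holant problems without auxiliary signatures. They grade the support of a signature by a charge and contract until only the neutral layer and the two endpoints survive. They call the result a *mountain*, and analyze its smallest cases through binary transfers and quaternary signatures. Our proof has analogous steps, for which we use their terminology but none of their theorems.

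Our first grading counts the modes whose occupation a term changes. A minimal contraction then consists of a diagonal layer and a layer that changes every mode. Near a suitable product state the extreme layer dominates, which yields a quadratic term (Section 4). A second mountain handles the case in which this term is singular (Section 5). Transfers reduce the remaining cases to degree four (Section 6), and Section 7 settles the quartic terms.

Contraction is a basic gadget in a Holant problem. In a Hamiltonian it requires ancillas held in a known state, and $S$ may be unable to single out any state. Section 3 removes this difficulty.

## 2 Known classifications and reductions

**Notation.** Put $a_j=c_j+c_j^\dagger$ and $b_j=-i(c_j-c_j^\dagger)$, and let $\gamma_j=(\gamma_{j1},\gamma_{j2})^{\mathsf T}=(a_j,b_j)^{\mathsf T}$. A *monomial* of even degree $p$ is $i^{p/2}$ times a product of $p$ distinct Majorana operators. Monomials are Hermitian involutions, and two of them anticommute exactly when they share an odd number of factors. Every interaction is a real combination of monomials. A monomial is *odd on mode $j$* if it contains exactly one of $a_j,b_j$. Put
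$$Z_j=ia_jb_j=2n_j-1,\qquad X_{jl}=ia_ja_l,\qquad Y_{jl}=ib_jb_l .$$

For a tensor $t\in(\mathbb R^2)^{\otimes p}$ and distinct modes, write
$$t[j_1,\dots,j_p]=i^{p/2}\sum_\mu t_{\mu_1\cdots\mu_p}\gamma_{j_1\mu_1}\cdots\gamma_{j_p\mu_p}.$$
For a matrix $Q$, and for $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, we have
$$Q[2,1]=-Q^{\mathsf T}[1,2],\qquad J[1,2]=2(c_1^\dagger c_2+c_2^\dagger c_1),\qquad X_{12}Y_{12}=-Z_1Z_2. \tag{1}$$

A *rotation* applies one element of $SO(2)$ to every $\gamma_j$. It preserves spectra and fixes each $Z_j$. The *even* and *odd sectors* of two modes are the spaces $Z_1Z_2=1$ and $Z_1Z_2=-1$. If $Q$ is symmetric with eigenvalues $q_1,q_2$, a rotation and (1) show that
$$Q[1,2]\text{ has eigenvalues }\pm(q_1-q_2)\text{ on the even sector and }\pm(q_1+q_2)\text{ on the odd sector.} \tag{2}$$

**Simulation.** A set $S$ *simulates* $S'$ if, given an $S'$-Hamiltonian $H'$ and $\varepsilon>0$, one can compute an $S$-Hamiltonian $H$ with $|\lambda(H)-\lambda(H')|\le\varepsilon$ in time polynomial in $1/\varepsilon$ and the size of $H'$. Simulation is transitive and gives a many-one reduction. All fixed coefficients below are algebraic, and irrational weights are rounded to inverse-polynomial precision.

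Fix an even $K\ge4$ that is at least twice the number of modes of any member of $S$. Consider the linear spaces of interactions on $K$ modes that contain $1$ and $S$ and have a basis simulated by $S$. Choose one, $\mathcal S$, of largest dimension. Interactions on fewer modes are padded with idle modes. By maximality,

> if $\mathcal S$ simulates $\mathcal S\cup\{h\}$ and $h$ acts on at most $K$ modes, then $h\in\mathcal S$.

In particular, $\mathcal S$ is closed under permutations of modes. It suffices to prove hardness for $\mathcal S$. For even $p\le K$, put
$$T_p=\{t: t[1,\dots,p]\in\mathcal S\}.$$
Each $T_p$ is closed under permutations of the tensor slots.

We use two known hardness results.

**Theorem 2.1** ([CM16, Theorem 7], [PM21, Theorem 6]). *With weights of both signs, the ground energy problem is QMA-hard for each of the following interactions:*

1. *any two-qubit interaction $\sum_{\mu,\nu\in\{x,y,z\}}C_{\mu\nu}\,\sigma^\mu\otimes\sigma^\nu$ with $\operatorname{rank}C\ge2$;*
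2. *the spin-1 Heisenberg interaction $\sum_\mu L^\mu\otimes L^\mu$.*

The next lemma is the ground energy form of the standard perturbative gadgets [KKR06, OT08, BH17].

**Lemma 2.2 (Perturbation).** *Let $H_0\ge0$ have nonzero kernel with projector $P$, and let its other eigenvalues be at least $1$. Write $H_0^+$ for its pseudoinverse. Let $V,W$ be Hermitian of norm at most $w$, where $w\ge1$, and suppose $PVP=0$. If $\Delta/w^2$ exceeds a sufficiently large constant, then*
$$\lambda(\Delta H_0+\sqrt\Delta\,V+W)=\lambda\bigl(P(W-VH_0^+V)P\big|_{\ker H_0}\bigr)+O(w^3/\sqrt\Delta).$$

*Proof.* Write $H$ for the operator on the left, and let $|E|\le3w^2$. The block of $H-E$ on $(\ker H_0)^\perp$ is positive definite, with inverse $H_0^+/\Delta+O(w/\Delta^{3/2})$. The Schur complement of this block is $P(W-VH_0^+V)P-E+O(w^3/\sqrt\Delta)$. It is positive semidefinite exactly when $H-E$ is. ∎

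With $V=0$, the lemma *compresses* $W$ to the ground space of $H_0$.

It also gives a *mediator rule*. Let $H_0$ be a fixed $\mathcal S$-Hamiltonian on ancillas, with a unique ground state of energy zero. Let $V$ be a fixed $\mathcal S$-Hamiltonian with $PVP=0$. Then the term $-PVH_0^+VP$ may be used with any nonnegative weight. Indeed, give each occurrence its own ancillas. Cross terms vanish because one occurrence of $V$ cannot remove an excitation from the ancillas of another.

**Lemma 2.3 (Three encodings).** *$\mathrm{FH}(\mathcal S)$ is QMA-hard if $\mathcal S$ contains*

1. *$X_{12}X_{34}$; or*
2. *both $Z_1Z_2$ and $X_{12}$; or*
3. *both $Z_1Z_2$ and $J[1,2]J[3,4]$.*

*Proof.* In each case we use one block of modes per qubit. The ground space of a block carries two anticommuting involutions of even degree. Those of different blocks commute, so they generate a multiple of the usual representation of the Pauli operators. We realize $\sigma^x\otimes\sigma^x+\sigma^z\otimes\sigma^z$ by compression and apply Theorem 2.1.

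(1) Use the four-Majorana encoding of [Kit06], with $H_0=1+X_{12}X_{34}$ and involutions $X_{12},X_{13}$.

(2) Use three modes and $H_0=1+ia_2(a_1-a_3)/\sqrt2$. Put $\eta=(a_1+a_3)/\sqrt2$. Then $Z_1$ and $Z_3$ compress to $i\eta b_1/\sqrt2$ and $i\eta b_3/\sqrt2$, which anticommute.

(3) Use the two-mode encoding of [LCV07], with $H_0=1+Z_1Z_2$ and involutions $Z_1$ and $J[1,2]/2$. ∎

## 3 Selecting states for contraction

Fix $r\in\{1,2\}$. A *state* is a density matrix on $r$ modes that commutes with parity. We identify it with its expectations of nonconstant monomials. The states form a compact convex semialgebraic set $\Omega$ with nonempty interior.

To *contract* an ordered $r$-tuple of modes of $h$ with a state $\rho$, delete the monomials of odd degree on that tuple. In the other monomials, replace the factor on the tuple by its expectation. If all modes are split into tuples and contracted, we obtain the *mean-field function* $h(\rho_1,\dots,\rho_j)$. Distinct monomials of even degree on every tuple give linearly independent functions.

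A state is *admissible* if contracting any member of $\mathcal S$ with it gives a member of $\mathcal S$. An *objective* is a linear combination of mean-field functions of members of $\mathcal S$, in variables taken from $\rho_1,\dots,\rho_m$.

**Lemma 3.1 (Selection).** *Minimize finitely many objectives in succession over $\Omega^m$. The final set of minimizers contains a tuple of admissible states.*

The first step of the proof is a de Finetti estimate of a familiar kind; compare [BrH16, KZE17]. The last step plays the role of passing to a core in valued constraint satisfaction [TZ16].

*Proof.* A *template* $H$ is a weighted sum of terms of the following form. Take a basis member of $\mathcal S$, mark some disjoint $r$-tuples of its modes with types in $\{1,\dots,m\}$, and place its other modes on a system. For $\rho\in\Omega^m$, let $H(\rho)$ be the result of contracting each tuple of type $i$ with $\rho_i$. If $w$ is the total absolute weight, then $H(\rho)$ is polynomial in $\rho$, with norm and Lipschitz constant $O(w)$ on bounded sets.

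Let $\mathcal M\subseteq\Omega^m$ be nonempty, compact and semialgebraic over the real algebraic numbers. Call $\mathcal M$ *enforceable* if, for every template $H$ and $\varepsilon>0$, one can compute in polynomial time an $\mathcal S$-Hamiltonian with ground energy within $\varepsilon$ of $\min_{\rho\in\mathcal M}\lambda(H(\rho))$.

*Step 1: $\Omega^m$ is enforceable.* Introduce $N$ clusters of $r$ ancilla modes for each type. Replace each term by its average over all assignments of distinct clusters, of the prescribed types, to the marked tuples. Call the result $H_N$. It has polynomial size because $K$ is fixed. Product states show that $\lambda(H_N)\le\min_\rho\lambda(H(\rho))$.

For the lower bound, expand the terms into monomials. An average over distinct clusters is within $O(1/N)$ in norm of the product of the separate cluster averages. If a cluster factor has odd degree, its $N$ copies anticommute, so their average has norm $N^{-1/2}$. We discard all such monomials, with error $O(w/\sqrt N)$. The remaining factors have even degree and act on separate tensor factors under the Jordan–Wigner map.

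Take a ground state and measure the clusters one at a time. On each cluster, measure a uniformly random one of its $L$ nonconstant monomials. Record the vector that has $L$ times the outcome in that coordinate and zero elsewhere. Conditioned on earlier outcomes, this vector has mean equal to the conditional state of the cluster, which lies in $\Omega$.

Let $\hat\rho_i$ be the average of the recorded vectors of type $i$, and let $\bar\rho_i\in\Omega$ be the average of their conditional means. Martingale differences are orthogonal, so $\mathbb E\|\hat\rho-\bar\rho\|=O(N^{-1/2})$. The recorded vectors give unbiased estimates of products of monomials on distinct clusters. Hence the energy is within $O(w/\sqrt N)$ of the average expectation of $H(\hat\rho)$ in the post-measurement state of the system. Therefore
$$\lambda(H_N)\ge\mathbb E\,\lambda(H(\bar\rho))-O(w/\sqrt N)\ge\min_\rho\lambda(H(\rho))-O(w/\sqrt N).$$
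A polynomial $N$ suffices.

*Step 2: minimizers are enforceable.* Let $\mathcal M$ be enforceable and let $G$ be a fixed template. Let $\lambda_*$ be the minimum of $\lambda(G(\rho))$ on $\mathcal M$, and let $\mathcal M'$ be the set of minimizers. The Łojasiewicz inequality [BCR98, Corollary 2.6.7] gives constants $c,q>0$ such that
$$\lambda(G(\rho))-\lambda_*\ge c\operatorname{dist}(\rho,\mathcal M')^q\qquad(\rho\in\mathcal M).$$

Given a template $H$, consider $H+\Lambda(G-\lambda_*)$, with $H$ and $G$ on disjoint systems. Their ground energies add. Within distance $\varepsilon/O(w)$ of $\mathcal M'$, the term $H$ gains at most $\varepsilon$. At greater distance, the penalty exceeds $2\max_\rho\|H(\rho)\|$ for some $\Lambda$ polynomial in $w$ and $1/\varepsilon$. Thus $\mathcal M'$ is enforceable. In particular, the set $\mathcal M_0$ of successive minimizers in the statement is enforceable.

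*Step 3: all remaining choices are equivalent.* Among the enforceable subsets of $\mathcal M_0$, choose $\mathcal M$ with minimal Zariski closure. It exists because the Zariski topology is Noetherian. Let $G$ be any template, with $\lambda_*$ and $\mathcal M'$ as in Step 2.

By minimality, $\mathcal M'$ is Zariski dense in $\mathcal M$. The polynomial $\det(G(\rho)-\lambda_*)$ vanishes on $\mathcal M'$, so it vanishes on $\mathcal M$. Thus $\lambda_*$ is an eigenvalue of $G(\rho)$ for every $\rho\in\mathcal M$. No eigenvalue is smaller, by the definition of $\lambda_*$. Hence $\lambda(G(\rho))$ is constant on $\mathcal M$.

Choose an algebraic point $\rho\in\mathcal M$. Every Hamiltonian built from $\mathcal S$ and its contractions with the $\rho_i$ has the form $H(\rho)$. Its ground energy equals the minimum over $\mathcal M$, so $\mathcal S$ simulates it. By maximality of $\mathcal S$, each $\rho_i$ is admissible. ∎

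**Corollary 3.2.**

1. *If a member of $\mathcal S$ has a nonconstant mean-field function on $r$-tuples, then $\mathcal S$ contains a nonscalar interaction on $r$ modes. In particular, if a member contains a nonconstant diagonal monomial, then $Z_1\in\mathcal S$.*
2. *Suppose $Z_1\in\mathcal S$. Write $h\in\mathcal S$ as $h_0+Z_\ell h_1+h'$, where $h_0,h_1$ do not involve mode $\ell$ and $h'$ is odd on it. Then $h_0,h_1\in\mathcal S$.*
3. *If $0\ne t\in T_p$, there are admissible two-mode states with $t(\rho_1,\dots,\rho_{p/2})\ne0$. Consequently $T_{p'}\ne0$ for all even $p'$ with $2\le p'\le p$.*

*Proof.* (1) Minimize $h(\rho_1,\dots,\rho_j)-h(\rho_1',\dots,\rho_j')$ to obtain two admissible tuples with different values. Change one argument at a time until the value changes. Contracting the other arguments leaves a nonscalar interaction. For $r=1$, the mean-field function is the diagonal part of $h$.

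(2) The empty and occupied states are the unique minimizers of $\pm Z_1$, so both are admissible. Their contractions are $h_0\mp h_1$.

(3) The mean-field function is nonzero, and it changes sign when the off-diagonal expectations of $\rho_1$ are negated. Its minimum is therefore negative. Contract some of the pairs with the states of an admissible minimizer. ∎

We refer to part (2) as *extraction*.

## 4 Obtaining a mountain

We first show that an off-diagonal term on two modes can be separated from the diagonal terms accompanying it.

**Lemma 4.1.** *If $Q[1,2]$ is the off-diagonal part of a two-mode member of $\mathcal S$, then $Q\in T_2$.*

*Proof.* If the diagonal part is scalar, there is nothing to prove. Otherwise $Z_1\in\mathcal S$, and we may assume that the member is $\alpha n_1n_2+Q[1,2]$. By (1), antisymmetrizing over the two modes puts the symmetric part of $Q$ in $T_2$. Subtract it. If an off-diagonal part remains, rescaling gives
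$$h_{12}=\alpha' n_1n_2+c_1^\dagger c_2+c_2^\dagger c_1\in\mathcal S .$$

Take an ancilla $m$, with $H_0=n_m$ and $V=h_{1m}\pm h_{2m}$. Then $VP=c_m^\dagger(c_1\pm c_2)P$. The mediator rule gives
$$-(c_1\pm c_2)^\dagger(c_1\pm c_2)=-n_1-n_2\mp\tfrac12J[1,2].$$
Both signs occur, so $J\in T_2$. ∎

**Lemma 4.2 (Mountain construction).** *Suppose $Z_1\in\mathcal S$ and $\mathcal S$ has a nondiagonal member. Then, for some even $j\ge2$ and some occupation string $x\in\{0,1\}^j$ with complement $\bar x$, the space $\mathcal S$ contains*
$$h=\alpha|\bar x\rangle\langle\bar x|+R,\qquad\alpha\ge0,\qquad R|x\rangle\ne0,$$
*where every monomial of $R$ is odd on all $j$ modes.*

*Proof.* Choose a nondiagonal member on the fewest modes, say $j$. If one of its nondiagonal monomials were not odd on some mode, extraction on that mode would give a smaller nondiagonal member. So the member is $D+R$, where $D$ is diagonal and $R\ne0$ is odd on every mode. In particular, $j$ is even.

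Choose $x$ with $R|x\rangle\ne0$. For each $\ell$ in turn, subtract the contraction of mode $\ell$ with the state $|x_\ell\rangle$. This leaves $R$ unchanged and makes $D$ vanish on every string that agrees with $x$ somewhere. Finally, change the overall sign if necessary. ∎

**Proposition 4.3.** *If $\mathcal S$ has a nondiagonal member, then $T_2\ne0$.*

*Proof.* Suppose first that $Z_1\notin\mathcal S$. Take a nonconstant monomial of a member. Pair its odd modes with each other, and pair the other modes arbitrarily. The resulting mean-field function is nonconstant. Corollary 3.2(1) gives a nonscalar two-mode member and shows that its diagonal part is scalar. Hence $T_2\ne0$.

Now suppose $Z_1\in\mathcal S$, and take the mountain $h$ of Lemma 4.2. Pair its modes consecutively, and write $x^{(i)}$ for the bits of $x$ on the $i$-th pair. Put that pair in the state
$$\cos\theta\,|x^{(i)}\rangle+e^{\sqrt{-1}\,\varphi_i}\sin\theta\,|\bar x^{(i)}\rangle,$$
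which has definite parity. Since $R$ maps each basis vector to a multiple of its complement, the expectation of $h$ is
$$\alpha\sin^j\theta+(\sin\theta\cos\theta)^{j/2}\,u(\varphi).$$

Here $u$ is a real combination of the distinct characters $e^{\sqrt{-1}(\pm\varphi_1\pm\dots\pm\varphi_{j/2})}$, in the sense that it is real-valued and lies in their span. One of its coefficients is $\langle\bar x|R|x\rangle\ne0$. Thus $u$ is nonzero with mean zero, so it takes a negative value. For small $\theta>0$, the expectation of $h$ is then negative.

The diagonal layer is nonnegative, so $R$ has negative expectation at an admissible minimizer. Contract all pairs except the first. The resulting two-mode member has a nonzero off-diagonal part, and Lemma 4.1 applies. ∎

The next lemma is used in both remaining branches.

**Lemma 4.4.** *Suppose $\mathcal S$ contains $Z_1$ and $h=Z_1Q[2,3]+a_1O$. Here $Q\ne0$, and $O$ is zero or has odd degree on modes $2,3$. Then $Z_1Z_2\in\mathcal S$.*

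*Proof.* Use $Z$ terms to hold two ancillas $m,m'$ in an occupation state that $Q[m,m']$ does not annihilate. Put
$$V=h_{1mm'}\pm h_{2mm'}=(Z_1\pm Z_2)Q[m,m']+(a_1\pm a_2)O .$$
Then $PVP=0$. The two summands lead to different ancilla parities, so $PVH_0^+VP$ has no cross term. The first summand contributes $\kappa(Z_1\pm Z_2)^2$ with $\kappa>0$. The second contributes a scalar, because $(a_1\pm a_2)^2=2$. The mediator rule therefore gives $Z_1Z_2$ with both signs. ∎

## 5 Singular binary terms

In this section $T_2\ne0$ contains no invertible matrix. Since $T_2$ is closed under transposition and $J\notin T_2$, all its members are symmetric. A real linear space of singular symmetric $2\times2$ matrices has dimension at most one. After a rotation, the off-diagonal part of every two-mode member of $\mathcal S$ is thus a multiple of $X=X_{12}$, and $X\in\mathcal S$.

### 5.1 Without a one-mode term

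**Lemma 5.1 (A second mountain).** *If $Z_1\notin\mathcal S$, then no member of $\mathcal S$ involves any $b_j$.*

*Proof.* Every two-mode member lies in the span of $1$ and $X$. For a two-mode state $\rho_i$, write $x_i$ for its expectation of $X$. Call a mean-field function on pairs *plain* if it depends only on the $x_i$.

Suppose a monomial of some member involves a $b$. Pairing its odd modes together gives a function that is not plain. Choose a member $h$ with a nonplain function on the fewest pairs, say $j$.

Lemma 3.1 gives admissible states $\psi_+,\psi_-$ with $X$-expectations $1,-1$. Put
$$\pi\rho_i=\tfrac{1+x_i}2\psi_++\tfrac{1-x_i}2\psi_-,\qquad D=h(\pi\rho_1,\dots,\pi\rho_j),\qquad R=h-D\ne0 .$$
By minimality of $j$, fixing any argument of $h$ to $\psi_\pm$ gives a plain function. Hence $R$ vanishes whenever an argument equals $\psi_\pm$.

It follows that **$R$ vanishes at every admissible tuple**. Indeed, for admissible $\rho_2,\dots,\rho_j$, the function $R(\cdot,\rho_2,\dots,\rho_j)$ is affine in $x_1$ and vanishes at $x_1=\pm1$.

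Choose any signs $\epsilon_i$. Subtracting the contraction with $\psi_{\epsilon_i}$ on each pair in turn gives a member with mean-field function
$$\alpha\prod_{i=1}^j(1-\epsilon_ix_i)+R. \tag{3}$$

Suppose $R\ne0$ at a tuple with some $x_i=\pm1$. Take $\epsilon_i$ to be this value. First minimize $-\epsilon_ix_i$, which makes the product in (3) zero. Then minimize (3) or its negative, whichever has a negative value. Lemma 3.1 gives an admissible tuple with $R\ne0$, a contradiction.

Thus $R$ vanishes whenever some $x_i=\pm1$. Evaluate any one argument at the four states $(1\pm X)(1\pm Y_{12})/4$. This shows that the four monomials commuting with $X$ do not occur in that argument. So $R$ contains a product of monomials $\Gamma_1,\dots,\Gamma_j$, each anticommuting with $X$, with a coefficient $c\ne0$.

Take all $\epsilon_i=1$, and change the overall sign so that $\alpha\ge0$. At the states $(1+\cos\theta\,X\pm\sin\theta\,\Gamma_i)/4$, with suitable signs, (3) equals
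$$\alpha(1-\cos\theta)^j-|c|\sin^j\theta .$$
This is negative for small $\theta>0$. The product in (3) is nonnegative, so $R<0$ at an admissible minimizer. This is again a contradiction. ∎

### 5.2 With a one-mode term

**Proposition 5.2.** *If $Z_1\in\mathcal S$ and $\mathcal S$ has a nonquadratic member, then $\mathrm{FH}(\mathcal S)$ is QMA-hard.*

*Proof.* The operator $X+Z_1+Z_2$ has a unique ground state, of energy $-\sqrt5$, in the even sector. The operator $X+Z_1-Z_2$ has one in the odd sector. Both states are admissible.

In both states $\langle X\rangle=-1/\sqrt5$, while $\langle Y_{12}\rangle$ is $-\langle X\rangle$ in the first and $\langle X\rangle$ in the second. The monomials $ia_1b_2$ and $ib_1a_2$ anticommute with both operators, so they have expectation zero. Combining these contractions with Corollary 3.2(2), we can extract the coefficient of $X$ or of $Y$ on any pair of modes.

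Suppose a monomial of a member has a mode carrying $b$ alone. Keep this mode and one other odd mode, chosen so that the remaining lone $a$'s and the remaining lone $b$'s are each even in number. Extract the coefficient of the rest of the monomial. This gives a two-mode member whose off-diagonal part involves $b$, which is impossible. So $b_j$ occurs only within $Z_j$.

Choose a nonquadratic member $h$ on the fewest modes, say $j$. For each mode, the part of $h$ not involving that mode belongs to $\mathcal S$ and is quadratic by minimality. Subtract these parts in turn, so that every monomial involves all $j$ modes. No monomial has degree at least six, since extracting a $Z$ or an $X$ would contradict minimality. There are three possibilities.

- If $j=4$, then $h$ is a nonzero multiple of $X_{12}X_{34}$.
- If $j=3$, then $h$ is a combination of $Z_1X_{23}$, $Z_2X_{13}$ and $Z_3X_{12}$. After relabelling, Lemma 4.4 gives $Z_1Z_2\in\mathcal S$.
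- If $j=2$, then $h=\alpha Z_1Z_2+\beta X$ with $\alpha\ne0$, so again $Z_1Z_2\in\mathcal S$.

Lemma 2.3(1) or (2) applies. ∎

## 6 Invertible binary terms: transfers and substitution

We now assume that $T_2$ contains an invertible matrix $g$. This section also covers the outcome of Lemma 5.1. In that case, discard the idle operators $b_j$, put $\gamma_j=a_j$, and regard $g=1$ as a $1\times1$ matrix.

Call the elements of $g^{-1}T_2$ *transfers*. They form a linear space containing the identity. Given transfers $M_{\ell j}$ for $\ell,j\le K$, let $h\circ M$ be the result of substituting
$$\gamma_\ell\mapsto\sum_jM_{\ell j}\gamma_j$$
in the monomials of $h$. Products are antisymmetrized, so a repeated Majorana operator gives zero.

**Lemma 6.1 (Substitution).** *The space $\mathcal S$ is closed under taking homogeneous parts and under $h\mapsto h\circ M$.*

*Proof.* Let $h\in\mathcal S$ have no constant term, and let $h_p$ be its nonzero homogeneous part of lowest degree $p$. It suffices to show that $h_p\circ M\in\mathcal S$. The identity substitution then gives $h_p\in\mathcal S$, and we subtract it and repeat.

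Consider a Hamiltonian of size $s$ built from $\mathcal S$ and $h_p\circ M$. For each occurrence of $h_p\circ M$ and each mode $\ell$ of $h$, add two ancilla modes $\ell,\ell'$. Collect the Majorana operators into vectors $\gamma_{\rm sys}$, $\gamma_{\rm anc}$ and $\gamma'_{\rm anc}$. Let $\widehat M$ be the block matrix collecting all the substitutions. Since $gM_{\ell j}\in T_2$, the operator
$$H_0=i\,\gamma_{\rm anc}'^{\,\mathsf T}(I\otimes g)\bigl(\gamma_{\rm anc}-\varepsilon\widehat M\gamma_{\rm sys}\bigr)$$
is an $\mathcal S$-Hamiltonian.

Its coefficient matrix $(I\otimes g)\,[\,I,\ -\varepsilon\widehat M\,]$ has full row rank. A singular value decomposition gives $H_0=\sum_ks_k\,i\xi_k'\xi_k$, where each $s_k$ is at least the least singular value of $g$. The $\xi_k'$ are orthonormal combinations of the primed operators. The $\xi_k$ are orthonormal combinations of the unprimed operators spanning the row space. Thus $H_0$ has a constant gap and an efficiently computable ground energy.

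The kernel of the coefficient matrix has as an orthonormal basis the columns of
$$U=\begin{pmatrix}\varepsilon\widehat M\\ I\end{pmatrix}\bigl(I+\varepsilon^2\widehat M^{\mathsf T}\widehat M\bigr)^{-1/2}.$$
The corresponding Majorana operators $\eta$ commute with $H_0$. They serve as the system operators on its ground space.

Expand an even operator on the unprimed modes into monomials in $\eta$ and $\xi$. A monomial containing $\xi_k$ anticommutes with $i\xi_k'\xi_k$, so it compresses to zero. Compression is therefore exactly the antisymmetrized substitution
$$\begin{pmatrix}\gamma_{\rm anc}\\ \gamma_{\rm sys}\end{pmatrix}\mapsto U\eta .$$

Keep the terms from $\mathcal S$ on the system modes. Replace each occurrence of $h_p\circ M$ by $\varepsilon^{-p}h$ on its unprimed ancillas. An antisymmetrized product of real linear forms in Majorana operators has norm at most the product of their Euclidean lengths. The compression is therefore within $\varepsilon^2\operatorname{poly}(s)$ of the desired Hamiltonian in $\eta$. Choose $\varepsilon$ inverse-polynomially small, and apply Lemma 2.2 to a shifted and rescaled $H_0$. ∎

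Substituting $\gamma_j\mapsto\pm\gamma_j$ and averaging with signs isolates the part of a member that is odd on prescribed modes.

**Corollary 6.2.** *If $S$ has a nonquadratic member, then $T_4\ne0$.*

*Proof.* That member has a nonzero homogeneous part of degree $p$ with $4\le p\le K$. Let $\gamma_{\ell_1\mu_1}\cdots\gamma_{\ell_p\mu_p}$ occur in it. Substitute $\gamma_\ell\mapsto\sum_{j:\,\ell_j=\ell}\gamma_j$, and isolate the part odd on all of the modes $1,\dots,p$. The result is a tensor in $T_p$ whose $(\mu_1,\dots,\mu_p)$ entry is the chosen coefficient. Apply Corollary 3.2(3). ∎

In the outcome of Lemma 5.1, this gives $X_{12}X_{34}\in\mathcal S$, and Lemma 2.3(1) gives hardness. From now on, $g$ is an invertible $2\times2$ matrix.

**Proposition 6.3.** *If $T_4$ contains a nonsymmetric tensor, then $\mathrm{FH}(\mathcal S)$ is QMA-hard.*

*Proof.* Antisymmetrizing two suitable slots gives $J\otimes Q\in T_4$ with $Q\ne0$. Corollary 3.2(3) lets us contract the second pair to obtain $J\in T_2$.

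Identifying the two modes of $J[1,2]$ turns it into $2Z_1$. Thus $\mathcal S$ contains $Z_1$ and $Z_1Q[2,3]$, and Lemma 4.4 gives $Z_1Z_2\in\mathcal S$. In $Z_1Z_2$, substitute $\gamma_1\mapsto\gamma_1+\gamma_2$ and $\gamma_2\mapsto\gamma_3+\gamma_4$. The part odd on all four modes is $J[1,2]J[3,4]$. Apply Lemma 2.3(3). ∎

## 7 Symmetric quartic terms

It remains to treat a nonzero space $T_4$ of symmetric tensors. Fix $0\ne f\in T_4$. We view $f$ both as a four-linear form on $\mathbb R^2$ and as a bilinear form on symmetric matrices, with
$$f(uu^{\mathsf T},vv^{\mathsf T})=f(u,u,v,v).$$

### 7.1 A nonscalar transfer

**Proposition 7.1.** *If $\dim T_2\ge2$, then $\mathrm{FH}(\mathcal S)$ is QMA-hard.*

*Proof.* Let $M$ be a nonscalar transfer. By Lemma 6.1, the form $f(Mu_1,u_2,u_3,u_4)$ lies in $T_4$, so it is symmetric.

Suppose $M$ has a real eigenvalue. Subtracting a scalar, we may assume that $Mv=\ell(v)u$ for a nonzero linear form $\ell$ and a nonzero vector $u$. If the form $\ell(u_1)f(u,u_2,u_3,u_4)$ is nonzero, its symmetry makes it a multiple of $\ell^{\otimes4}$. If it is zero, then $f$ is a multiple of the fourth power of a linear form annihilating $u$. Either way, a rotation gives $X_{12}X_{34}\in\mathcal S$, and Lemma 2.3(1) applies.

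Otherwise $M$ has eigenvectors $v,\bar v$ with distinct conjugate eigenvalues. Symmetry gives $f(Mv,\bar v,\cdot,\cdot)=f(v,M\bar v,\cdot,\cdot)$, so $f(v,\bar v,\cdot,\cdot)=0$. Hence $f=\operatorname{Re}(\alpha z^{\otimes4})$, where $z$ is the complex linear form with $z(v)=1$ and $z(\bar v)=0$.

Corollary 3.2(3) gives a nonzero $\operatorname{Re}(\beta z^{\otimes2})\in T_2$. Applying $M$ in one slot multiplies $\alpha$ or $\beta$ by a nonreal number, so all values of $\alpha$ and $\beta$ occur. Put $A=\operatorname{Re}z^{\otimes2}$ and $B=\operatorname{Im}z^{\otimes2}$. Then
$$A,B\in T_2,\qquad A\otimes A-B\otimes B\in T_4 .$$

Since $z:\mathbb R^2\to\mathbb C$ is bijective, every nonzero real combination of $A$ and $B$ is indefinite. By (2), $A[1,2]$ has a unique ground state, which lies in the even sector. On that sector, $A[1,2]$ and $B[1,2]$ are traceless and linearly independent, so they have no common eigenvector.

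Hold two ancillas $m,m'$ in the ground state of $A[m,m']$. Let $V$ be $(A\otimes A-B\otimes B)[m,m',1,2]$ minus its contraction with this state. Only the $B\otimes B$ term excites the ancillas. The mediator rule gives $-\kappa B[1,2]^2$ with $\kappa>0$.

By (2), this is a constant minus a positive multiple of $Z_1Z_2$. We may therefore compress each pair of modes to its even sector, which is a qubit. On these qubits, $A\otimes A-B\otimes B$ has rank two. Theorem 2.1(1) applies. ∎

### 7.2 Only scalar transfers

Write
$$d=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad e=\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
and let $t_k$ be the entry of $f$ with $k$ indices equal to $2$.

**Lemma 7.2 (Positivity).** *Suppose $\dim T_2=1$. After possibly replacing $f$ by $-f$, we have $f(u,u,v,v)\ge0$ for all $u,v$, and the matrix $f(I,\cdot)$ is positive definite.*

*Proof.* Corollary 3.2(3) gives a nonzero symmetric member of $T_2$, so $g$ is symmetric. After a rotation and a sign change, $g=\operatorname{diag}(g_1,g_2)$ with $g_1>0$ and $g_2\ne0$.

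For a two-mode state, let $\delta$ be the symmetric part of the matrix $\langle i\gamma_{1\mu}\gamma_{2\nu}\rangle$. These matrices fill the ball $\mathbb B$ of symmetric matrices of operator norm at most one. Indeed, $u^{\mathsf T}\delta u$ is the expectation of an involution for each unit vector $u$. Conversely, rotations of the states $(1+xX_{12})(1+yY_{12})/4$, with $|x|,|y|\le1$, realize all of $\mathbb B$. The mean-field functions of $g$ and $f$ are $g(\delta)=\operatorname{tr}(g\delta)$ and $f(\delta,\delta')$.

The unique maximizer of $g$ on $\mathbb B$ is $\delta_0=\operatorname{diag}(1,\operatorname{sgn}g_2)$, so it comes from an admissible state. For each admissible $\delta$, we have $f(\delta,\cdot)=c(\delta)g$ for some scalar $c(\delta)$. Symmetry gives $c(\delta)g(\delta_0)=c(\delta_0)g(\delta)$. Hence, for one constant $\kappa$,
$$f(\delta,\cdot)=\kappa\,g(\delta)\,g\qquad\text{for all admissible }\delta. \tag{4}$$
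Corollary 3.2(3) shows that $\kappa\ne0$. Choose the sign of $f$ so that $\kappa>0$.

The function $f(\delta-\delta_0,\delta'-\delta_0)$ is an objective. At an admissible minimizer it equals $\kappa\,g(\delta-\delta_0)\,g(\delta'-\delta_0)$, which is nonnegative. Thus
$$f(\delta-\delta_0,\delta'-\delta_0)\ge0\qquad(\delta,\delta'\in\mathbb B). \tag{5}$$

If $g_2>0$, then $\delta_0=I$. Take $\delta=I-uu^{\mathsf T}$ and $\delta'=I-vv^{\mathsf T}$ in (5), for unit vectors $u,v$. This proves the first assertion, and (4) proves the second.

If $g_2<0$, then $\delta_0=d$. Take $\delta=d\cos\theta+e\sin\theta$ in (5), and let $\theta$ tend to zero from both sides. This gives $f(e,\delta'-d)=0$ for every $\delta'\in\mathbb B$. Hence $f(e,\cdot)=0$, that is, $t_1=t_2=t_3=0$. By (4), $f(d,\cdot)=\operatorname{diag}(t_0,-t_4)$ is a positive multiple of $g$. So $t_0,t_4>0$, and both assertions follow. ∎

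**Proposition 7.3.** *If $\dim T_2=1$, then $\mathrm{FH}(\mathcal S)$ is QMA-hard.*

*Proof.* We compute the ground space of $f[1,2,3,4]$, with $f$ as in Lemma 7.2. On modes $1,2$, put
$$\tau=\tfrac12(X_{12}+Y_{12}),\qquad\sigma=\tfrac12(X_{12}-Y_{12}),\qquad\sigma'=\tfrac12e[1,2],$$
and define the same operators on any other pair. By (2), $\tau$ vanishes on the even sector and has eigenvalues $\pm1$ on the odd sector. The operators $\sigma,\sigma'$ vanish on the odd sector and are anticommuting involutions on the even sector. Bilinear expansion gives
$$f[1,2,3,4]=f\bigl((\tau I+\sigma d+\sigma'e)_{12},\ (\tau I+\sigma d+\sigma'e)_{34}\bigr). \tag{6}$$

Rotations act on the plane spanned by $d,e$ through twice the angle. We may therefore assume that $f(d,e)=0$ and that $\alpha=f(d,d)$ is at least $\beta=f(e,e)$. Put $\omega=f(I,I)$ and $\nu=\sqrt{f(I,d)^2+f(I,e)^2}$. By Lemma 7.2,
$$\beta=4t_2\ge0,\qquad\alpha+\beta=t_0+2t_2+t_4=\omega,\qquad\nu<\omega .$$

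Equation (6) gives the following spectrum.

| Sectors of pairs $12$ and $34$ | Eigenvalues |
|---|---|
| even, even | $\pm\omega$ and $\pm(\alpha-\beta)$ |
| odd, odd | $\pm\omega$, each twice |
| one even, one odd | $\pm\nu$ |

The ground energy is $-\omega$. We use one block of four modes per site and compress to the ground space of $f$ in each block. Primes on mode labels refer to a second block.

*Case $\beta>0$.* The ground space has dimension three. Since $f$ is symmetric, $f[1,2,3,4]$ is alternating in its four modes. It is therefore invariant under $SO(4)$ acting on the mode labels. The operators $-\tau_{23},-\tau_{31},-\tau_{12}$ generate a subgroup of this action and satisfy the angular momentum relations. On the ground space, $\tau_{12}$ has eigenvalues $-1,0,1$. Thus the ground space is a spin 1.

The operators $\sigma_{12}$ and $\sigma'_{12}$ compress to zero. They annihilate the two ground states in the odd sectors. They preserve the even sectors, where the only ground state is maximally entangled between the pairs. The same conclusion holds for the pairs $23$ and $31$, by cyclic symmetry.

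By (6), $f[j,l,j',l']$ compresses to $\omega\,\tau_{jl}\tau_{j'l'}$ for each of these three pairs. Their sum is $\omega$ times the spin-1 Heisenberg interaction. Theorem 2.1(2) applies.

*Case $\beta=0$.* Now $t_2=0$ and $\alpha=\omega$. The ground space is the $(-1)$-eigenspace of
$$\tau_{12}\tau_{34}+\sigma_{12}\sigma_{34}=\tfrac12(X_{12}X_{34}+Y_{12}Y_{34}).$$
It is therefore defined by $X_{12}X_{34}=Y_{12}Y_{34}=-1$. It carries two qubits, one with Pauli operators $X_{12},X_{13}$ and one with Pauli operators $Y_{12},Y_{13}$.

Each monomial $ia_jb_l$ within a block anticommutes with $X_{12}X_{34}$ and compresses to zero. Since $t_2=0$, the term $f[j,l,j',l']$ compresses to
$$t_0X_{jl}X_{j'l'}+t_4Y_{jl}Y_{j'l'}.$$

Let $H$ be any Hamiltonian built from $\sigma^x\otimes\sigma^x+\sigma^z\otimes\sigma^z$. Using the pairs $12$ and $13$, we obtain $t_0H\otimes1+t_4\,1\otimes H$. Here $t_0,t_4\ge0$ and $t_0+t_4=\omega>0$, so its ground energy is $\omega\lambda(H)$. Theorem 2.1(1) applies. ∎

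## 8 Completing the trichotomy

*Proof of Theorem 1.1.* We begin with the upper bounds. A quadratic Hamiltonian is a constant plus $\sum_ks_k\,i\xi_k'\xi_k$ in a suitable orthonormal Majorana basis. The $s_k$ can be approximated in polynomial time, so the problem is in P. For diagonal interactions, an occupation string is an NP witness. In general, the Jordan–Wigner map sends each monomial to a Pauli string. A verifier can sample a monomial according to its absolute weight and measure it, so the problem is in QMA.

Suppose $S$ is diagonal and not quadratic. Some monomial of a member contains at least two factors $Z_j$. Corollary 3.2 gives $Z_1\in\mathcal S$ and, by extraction, $Z_1Z_2\in\mathcal S$. Hence Max-Cut reduces to $\mathrm{FH}(S)$.

Finally, suppose $S$ has a nondiagonal member and a nonquadratic member. Proposition 4.3 gives $T_2\ne0$.

If $T_2$ contains no invertible matrix and $Z_1\in\mathcal S$, then Proposition 5.2 gives hardness. If it contains no invertible matrix and $Z_1\notin\mathcal S$, then Lemma 5.1, Corollary 6.2 and Lemma 2.3(1) give hardness.

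If $T_2$ contains an invertible matrix, then $T_4\ne0$ by Corollary 6.2. Proposition 6.3 applies when $T_4$ contains a nonsymmetric tensor. Otherwise Proposition 7.1 or 7.3 applies, according to the dimension of $T_2$.

In every case $\mathrm{FH}(\mathcal S)$ is QMA-hard. Since $S$ simulates $\mathcal S$, so is $\mathrm{FH}(S)$. ∎

**Remark 8.1 (Fixed particle number).** If $S$ conserves particle number, the hardness statements also hold at half filling. Add $n$ idle modes to an instance on $n$ modes. The least energy with exactly $n$ particles then equals the original ground energy on Fock space.

## References

Theorem numbers refer to the arXiv versions.

- [BCR98] J. Bochnak, M. Coste, M.-F. Roy. *Real Algebraic Geometry*. Springer, 1998.
- [BH17] S. Bravyi, M. Hastings. On complexity of the quantum Ising model. *Commun. Math. Phys.* 349, 2017.
- [BrH16] F. Brandão, A. Harrow. Product-state approximations to quantum states. *Commun. Math. Phys.* 342, 2016.
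- [CM16] T. Cubitt, A. Montanaro. Complexity classification of local Hamiltonian problems. *SIAM J. Comput.* 45, 2016. arXiv:1311.3161.
- [Hec26] E. Hecker. The complexity of single-interaction Hamiltonians. arXiv:2609.39592, 2026.
- [Jon00] P. Jonsson. Boolean constraint satisfaction: complexity results for optimization problems with arbitrary weights. *Theoret. Comput. Sci.* 244, 2000.
- [Kit06] A. Kitaev. Anyons in an exactly solved model and beyond. *Ann. Phys.* 321, 2006.
- [KKR06] J. Kempe, A. Kitaev, O. Regev. The complexity of the local Hamiltonian problem. *SIAM J. Comput.* 35, 2006.
- [KSV02] A. Kitaev, A. Shen, M. Vyalyi. *Classical and Quantum Computation*. AMS, 2002.
- [KZE17] C. Krumnow, Z. Zimborás, J. Eisert. A fermionic de Finetti theorem. *J. Math. Phys.* 58, 2017.
- [LCV07] Y.-K. Liu, M. Christandl, F. Verstraete. Quantum computational complexity of the N-representability problem: QMA complete. *Phys. Rev. Lett.* 98, 2007.
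- [LMW26] C. Liu, B. Meng, J. Wang. A full complexity dichotomy for complex-valued Boolean Holant problems. arXiv:2610.00081, 2026.
- [MS26] K. Marwaha, J. Sud. A complexity phase transition at the EPR Hamiltonian. arXiv:2604.13026, 2026.
- [OIWF22] B. O'Gorman, S. Irani, J. Whitfield, B. Fefferman. Intractability of electronic structure in a fixed basis. *PRX Quantum* 3, 2022.
- [OT08] R. Oliveira, B. Terhal. The complexity of quantum spin systems on a two-dimensional square lattice. *Quantum Inf. Comput.* 8, 2008.
- [PM21] S. Piddock, A. Montanaro. Universal qudit Hamiltonians. *Commun. Math. Phys.* 382, 2021. arXiv:1802.07130.
- [Sch78] T. Schaefer. The complexity of satisfiability problems. *STOC*, 1978.
- [SV09] N. Schuch, F. Verstraete. Computational complexity of interacting electrons and fundamental limitations of density functional theory. *Nature Physics* 5, 2009.
- [TZ16] J. Thapper, S. Živný. The complexity of finite-valued CSPs. *J. ACM* 63, 2016.
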